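\documentclass{amsart}
\usepackage{amsmath, amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}
\title[The exceptional set in Littlewood's theorem]{The sharp size of the exceptional set in a theorem of Littlewood}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Littlewood, Lewis and Wu, an entire function of finite order takes almost every value mainly on a set of small density. We determine how many preimages can be left over. If the order is $\rho$ and the set may have density $O(r^{-\delta})$, then it can be chosen to miss at most $r^{\rho\Theta(\delta/\rho)+o(1)}$ preimages of modulus less than $r$. Here $\Theta$ is an explicit transform of the universal integral means spectrum, and $\Theta(s)\asymp\sqrt s$ for $s\le1$. For every $\rho\ge1/2$ we construct a function with a bounded set of singular values which attains this bound for all $\delta$ at once. The lower bound known before was logarithmic.
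\end{abstract}
\maketitle

\section{Introduction and Main Results}

We write $D(z,r)$ for the open disk with center $z$ and radius $r$, and put $\D_r=D(0,r)$, $\D=\D_1$ and $\HH=\{\re z>0\}$. Cardinality is denoted by $\#$, area by $|\cdot|$ or $dA$, and $\dens(S,\D_r)=|S\cap\D_r|/|\D_r|$. A Borel set $S\subset\C$ is called \emph{$\delta$-thin} if $\dens(S,\D_r)\le Cr^{-\delta}$ for some $C$ and all $r>0$. Given such a set and an entire function $f$, the \emph{exceptional preimages} of $w\in\C$ are the points of
\[
E_w=f^{-1}(w)\setminus S.
\]
The class $\cB$ consists of the transcendental entire functions whose critical values and finite asymptotic values form a bounded set.

Littlewood \cite{Li} conjectured that there is $\alpha>0$ such that
\begin{equation}\label{LW}
\iint_\D\frac{|P'|}{1+|P|^2}\,dA\le Cn^{1/2-\alpha}
\end{equation}
for all polynomials $P$ of degree $n$, and he derived a consequence for value distribution. After partial results of Eremenko and Sodin \cite{ES}, the conjecture was established by Lewis and Wu. We quote the consequence in the form given in \cite{Ge}.

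\begin{thm}[Littlewood \cite{Li}; Lewis, Wu \cite{LW}]\label{Littlewood}
Let $f$ be entire of order $\rho\in(0,\infty)$, and let $0<\delta<\min\{2,2\alpha\rho\}$. There is an open $\delta$-thin set $S$ such that $\#(E_w\cap\D_r)\le r^{(1-\alpha)\rho+\delta/2+o(1)}$ for almost every $w$.
\end{thm}

A typical value has about $r^\rho$ preimages in $\D_r$, so nearly all of them lie in $S$. It is natural to ask how large $E_w$ really has to be. This question is connected with the area property and with the invariance of order studied by Epstein and Rempe-Gillen \cite{ER} and Bishop \cite{Bi}. The best lower bound that we know of is due to Geyer, who used Poincar\'e functions of quadratic polynomials with Siegel disks.

\begin{thm}[Geyer \cite{Ge}]\label{Geyer}
For almost all $\rho>\log2/\log3$, and for some $\rho$ arbitrarily close to $1/2$, there are $f\in\cB$ of order $\rho$ and a set $W$ of positive area with the following property. If $\delta>0$ and $S$ is $\delta$-thin, then $\#(E_w\cap\D_r)\ge(\rho/\log2-o(1))\log r$ for almost every $w\in W$.
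\end{thm}

(The statement in \cite{Ge} reads ``every $w\in W$''. The proof gives almost every $w$, and no more is possible, since any countable set can be added to $S$.)

We close the gap between these two theorems. The answer involves the \emph{universal integral means spectrum}
\[
B(t)=\sup_\varphi\ \limsup_{r\to1^-}\frac{\log\int_0^{2\pi}|\varphi'(re^{i\theta})|^t\,d\theta}{\log(1/(1-r))},
\]
where $\varphi$ ranges over the bounded univalent functions in $\D$; see \cite{Ma,Po}. Eremenko \cite{Er} conjectured that the supremum of the exponents $\alpha$ in \eqref{LW} is $1/2-B(1)$. Beliaev and Smirnov \cite{BS1} proved this with the help of an unpublished theorem of Binder and Jones. Recently Binder, Ivrii, Prause and Smirnov \cite{BIPS}, simplifying and extending arguments released by OpenAI, showed that
\begin{equation}\label{BIPS}
B(t)\le t^2/4\qquad(0\le t\le2).
\end{equation}
Even the best value of $\alpha$ leaves an exponent above $\rho/2$ in Theorem \ref{Littlewood}. To obtain the correct exponent one needs all the values $B(t)$, $0<t<2$. Put
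\begin{equation}\label{Theta}
\Pi(t)=B(t)+1-t,\qquad \Theta(s)=\inf_{0<t<2}\frac{2\Pi(t)+ts}{2-t}\quad(s>0).
\end{equation}

\begin{thm}\label{Main}
{\rm(a)} Let $f$ be an entire function of order $\rho\in(0,\infty)$, and let $0<\delta<2$. There is an open $\delta$-thin set $S$ such that, for almost every $w\in\C$,
\[
\limsup_{r\to\infty}\frac{\log^+\#(E_w\cap\D_r)}{\log r}\le\rho\,\Theta(\delta/\rho).
\]

{\rm(b)} For every $\rho\in[1/2,\infty)$ there is a function $f\in\cB$ of order $\rho$ such that, for every $\delta>0$, every $\delta$-thin set $S$ and almost every $w\in\C$,
\[
\liminf_{r\to\infty}\frac{\log^+\#(E_w\cap\D_r)}{\log r}\ge\rho\,\Theta(\delta/\rho).
\]
\end{thm}

The function $B$ is not known explicitly, but the size of the exponent can be determined up to an absolute factor.

\begin{cor}\label{Cor}
If $\delta\ge\rho$, the exponent $\rho\,\Theta(\delta/\rho)$ equals $\rho$. If $0<\delta<\rho$, then
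\[
\max\bigl\{\delta,\ c\sqrt{\rho\delta}\bigr\}\le\rho\,\Theta(\delta/\rho)\le2\sqrt{\rho\delta}-\delta<\rho,
\]
where $c>0$ is an absolute constant.
\end{cor}

Thus the logarithm in Theorem \ref{Geyer} becomes a power of $r$, the power is optimal, and the conclusion holds for all orders $\rho\ge1/2$ and almost all values in the plane. Part (a) improves Theorem \ref{Littlewood} as well: the exponent tends to $0$ with $\delta$, and there is a power saving in the whole range $\delta<\min\{2,\rho\}$.

\begin{rem}
The range of $\rho$ in (b) is complete, because functions in $\cB$ have order at least $1/2$ \cite{BE,La}. The condition $\delta<2$ in (a) is natural, as a $2$-thin set has finite area. We do not decide whether (a) is sharp for $\rho<1/2$, or for functions with finitely many singular values. The preprint \cite{BIPS} is used only for the explicit upper bound in Corollary \ref{Cor}, and the theorem of Binder and Jones is not used at all.
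\end{rem}

\section{Proofs}

Part (a) rests on a packing estimate for harmonic measure on a union of disks (Lemma \ref{Packing}). This is a finite-scale form of the statement announced by Binder and Jones, that arbitrary plane domains have the same universal spectrum as simply connected ones. We prove it by combining the wringing deformation of Branner and Hubbard \cite{BH} with the maximum principle. That idea is due to Binder, Makarov and Smirnov \cite{BMS}, who applied it to polynomial Julia sets. Here it is applied to a Green function, with no dynamics.

For part (b) we place nearly extremal continua along the boundary of a half-plane, and pass to an entire function by an approximation theorem of Rempe-Gillen \cite{Re}. The final Borel--Cantelli argument extends the one in \cite{Ge}. Lemmas \ref{Uniform}, \ref{Product} and \ref{Attain} are versions of the fractal approximation and Legendre duality of Carleson and Jones \cite{CJ} and Makarov \cite{Ma}. We prove them in the form that we need.

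The letters $c,C$ denote positive constants that may change from line to line, and $\asymp$ means comparability up to such constants. Let $\Sigma$ be the class of univalent functions $\varphi(\zeta)=\zeta+O(1/\zeta)$ in $\Delta=\{|\zeta|>1\}$. We use Koebe's theorems freely, together with the following classical facts \cite{Po}. If $\varphi\in\Sigma$, then
\[
\C\setminus\varphi(\Delta)\subset\overline\D_2,\qquad|\varphi(\zeta)-\zeta|\le3,\qquad 1-|\zeta|^{-2}\le|\varphi'(\zeta)|\le(1-|\zeta|^{-2})^{-1}.
\]
Also $\max\{0,t-1\}\le B(t)\le t$ for $t\ge0$. Hence $\Pi\ge0$ and $\Pi(0)=1$. It follows that $0\le\Theta\le1$, the upper bound by letting $t\to0$ in \eqref{Theta}. Being concave, $\Theta$ is continuous on $(0,\infty)$.

\subsection{Gluing conformal maps}
Put
\[
a_k=2^k/k,\qquad b_k=4a_k+i2^k,\qquad A=\{1<|\zeta|\le2,\ |\arg\zeta|\le\pi/4\}.
\]
Fix $k_0$ so large that $784\sum_{k\ge k_0}k^{-2}\le1/4$. In particular $250a_k<2^k/10$ for $k\ge k_0$.

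\begin{lem}\label{Glue}
For any sequence $\varphi_k\in\Sigma$, $k\ge k_0$, there are univalent maps $\phi:\HH\to\HH$ and $h_k:A\to\HH$ with the following properties, in which all constants are absolute.
\begin{enumerate}
\item[(i)] $\re\xi\le\re\phi(\xi)$ and $|\xi|\le C(1+|\phi(\xi)|)$ for all $\xi\in\HH$. Every $x>0$ equals $\phi(\xi)$ for some $\xi$ with $\re\xi\ge x/2$.
\item[(ii)] $\phi\circ h_k=b_k+a_k\varphi_k$, and for $\zeta,\zeta'\in A$,
\[
\re h_k(\zeta)\asymp a_k(|\zeta|-1),\qquad|h_k(\zeta)-h_k(\zeta')|\asymp a_k|\zeta-\zeta'|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Gamma_k$ be the image under $z\mapsto b_k+a_kz$ of the union of $\C\setminus\varphi_k(\Delta)$ and the curve $\varphi_k((-\infty,-1))$. This set is closed and connected, it meets the imaginary axis, and $\Gamma_k\cap\overline\HH\subset D(i2^k,7a_k)$. Let $\Omega$ be the component of $\HH\setminus\bigcup_k\Gamma_k$ that contains the positive axis. The function
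\[
v(z)=\re z\cdot\Bigl(1-\sum_{k\ge k_0}\frac{49a_k^2}{|z-i2^k|^2}\Bigr)
\]
is harmonic in $\HH$, and $v\le0$ on $\Gamma_k\cap\HH$. For each $z$, at most one $k$ has $|z-i2^k|<2^k/4$. By the choice of $k_0$, therefore, $v\ge\frac12\re z$ outside the disks $D(i2^k,14a_k)$.

Define $\Omega_N$ like $\Omega$, using only $k\le N$. It is simply connected, and $\HH\setminus\Omega_N$ is bounded. So there is a conformal map $q_N:\Omega_N\to\HH$ with $q_N(z)=z+O(1)$ at $\infty$ and $\im q_N(1)=0$. The maximum principle gives $v\le\re q_N\le\re z$. By Carath\'eodory's kernel theorem, a subsequence converges to a conformal map $q:\Omega\to\HH$ with
\begin{equation}\label{Martin}
v(z)\le\re q(z)\le\re z.
\end{equation}
Let $\phi=q^{-1}$. For (i) it remains to show that $|q(z)|\le C(1+|z|)$.

By \eqref{Martin} and the gradient estimate for harmonic functions, $|q'|\le C$ on $[1,\infty)$. The same holds on the semicircles $|z|=r=3\cdot2^{k-1}$, $k\ge k_0$, because $q$ extends by reflection to $1.1\cdot2^k<|z|<1.9\cdot2^k$ with $|\re q|\le|\re z|$. Thus $q$ maps such a semicircle to a crosscut of $\HH$ contained in $\D_{Cr}$. The part of $\Omega$ outside the semicircle has unbounded image, by \eqref{Martin}. Hence $\Omega\cap\D_r$ is mapped into $\D_{Cr}$, and (i) follows.

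Let $A'=\{1<|\zeta|<200,\ \re\zeta>0\}$. The set $b_k+a_k\varphi_k(A')$ is connected, lies in $\HH\cap D(i2^k,250a_k)$, and misses every $\Gamma_j$. It contains the point $z^*=b_k+a_k\varphi_k(100)\in\Omega$, so it lies in $\Omega$. Put $h_k=q(b_k+a_k\varphi_k)$ on $A'$. This function is bounded, and $\re h_k\to0$ as $|\zeta|\to1$. It therefore extends by reflection to a univalent function in $\{1/200<|\zeta|<200,\ \re\zeta>0\}$.

Apply Koebe's theorems on compact subsets of this fixed domain. They give the estimates in (ii) with $|h_k'(1)|$ in place of $a_k$, and also $\re h_k(100)\asymp|h_k'(1)|$. Finally, $\re h_k(100)=\re q(z^*)\asymp a_k$ by \eqref{Martin}.
\end{proof}

A first consequence is that the spectrum controls the class $\Sigma$ uniformly.

\begin{lem}\label{Uniform}
For $t\ge0$, $\epsilon>0$ and $M>1$,
\[
\sup_{\varphi\in\Sigma}\iint_{1<|\zeta|<M}|\varphi'(\zeta)|^t(|\zeta|-1)^{B(t)-1+\epsilon}\,dA<\infty.
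\]
\end{lem}

\begin{proof}
Since $|\varphi'|\le4/3$ for $|\zeta|\ge2$, and since we may rotate $\varphi$, it suffices to bound the integral $I(\varphi)$ of the same integrand over $A$. Apply Lemma \ref{Glue} to any sequence $(\varphi_k)$. Let $\sigma(u)=(1+u)/(1-u)$. Then $U=1/(1+\phi\circ\sigma)$ is bounded and univalent in $\D$, so
\[
I^*=\iint_\D|U'(u)|^t(1-|u|)^{B(t)-1+\epsilon}\,dA<\infty.
\]
We have $|h_k|\le C2^k$ by (i). Substituting $u=\sigma^{-1}(h_k(\zeta))$ and using (ii), we get $I(\varphi_k)\le C_kI^*$, where $C_k$ depends only on $k$, $t$ and $\epsilon$. If $I$ were unbounded on $\Sigma$, we could choose $\varphi_k$ with $I(\varphi_k)>kC_k$ for all $k$, a contradiction.
\end{proof}

\subsection{The upper bound}

\begin{lem}\label{Packing}
Let $0<t\le2$, $\epsilon>0$, $n\ge2$ and $0<\ell\le1/100$. Let $u$ be continuous and subharmonic in $\D_5$, with $0\le u\le n$. Suppose that $z_1,\dots,z_N\in\D$ have mutual distances at least $100\ell$, and that for each $j$,
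\[
u=0\ \text{ on } D(z_j,\ell),\qquad\max_{|z-z_j|\le20\ell}u(z)\ge1.
\]
Then $N\le Cn$ and $N\ell^t\le Cn^{\Pi(t)+\epsilon}$, where $C$ depends only on $t$ and $\epsilon$.
\end{lem}

\begin{proof}
\emph{Step 1: harmonic measure.} Let $K_j=\overline{D(z_j,\ell)}$ and $K=\bigcup K_j\subset\D_2$. Let $\kappa\le2$ be the capacity of $K$ and $\omega$ its equilibrium measure. The Green function with pole at infinity is
\[
G(z)=\int\log|z-x|\,d\omega(x)-\log\kappa.
\]
Put $m_j=\omega(K_j)$. Since $G\ge\log2$ on $|z|=4$, the maximum principle gives $G\ge(\log2)\,u/n$ in $\D_4$.

The function $G$ is positive and harmonic for $\ell<|z-z_j|<99\ell$, and its mean over $|z-z_j|=r$ in this range is $m_j\log(r/\ell)$. By Harnack's inequality, $G\asymp m_j$ on $|z-z_j|=20\ell$. Hence $m_j\ge c/n$, which proves $N\le Cn$. Moreover,
\begin{equation}\label{Collar}
G(z)\le Cm_j\log(|z-z_j|/\ell)\qquad(\ell\le|z-z_j|\le20\ell).
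\end{equation}
Choose $m\in[c/n,1]$ such that $J=\{j:m\le m_j<2m\}$ has at least $cN/\log n$ elements. Put
\[
\gamma_0=m/10,\qquad\gamma_1=\log(4/\kappa)>\gamma_0.
\]
By \eqref{Collar}, there is an absolute constant $c_0>0$ such that $G<\gamma_0$ on $D(z_j,(1+c_0)\ell)$ for $j\in J$. The formula for $G$ shows that $\overline\D_2\subset\{G\le\gamma_1\}\subset\overline\D_6$, and that $G$ increases along rays from the origin outside $\D_2$. So $\{G\le\gamma_1\}$ is a star-shaped compact set.

\emph{Step 2: wringing.} For $\tau\in\HH$ let
\[
\mu_\tau=\frac{\tau-1}{\tau+1}\cdot\frac{\overline{\partial_zG}}{\partial_zG}\quad\text{on }\{\gamma_0<G<\gamma_1\},\qquad\mu_\tau=0\quad\text{elsewhere}.
\]
Let $\psi_\tau(z)=z+O(1/z)$ be the quasiconformal homeomorphism of $\C$ with Beltrami coefficient $\mu_\tau$. It depends holomorphically on $\tau$ \cite{AB}, and $\psi_1$ is the identity. Since $\psi_\tau$ is conformal outside $\overline\D_6$, it maps $\overline\D_6$ into $\overline\D_{12}$. It is also conformal in $D(z_j,(1+c_0)\ell)$ for $j\in J$. Consequently
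\[
\tau\mapsto\sum_{j\in J}|\psi_\tau'(z_j)|^t
\]
is a bounded subharmonic function in $\HH$, equal to $\#J$ at $\tau=1$.

Let $\eta=\gamma_0/\gamma_1<1$. By the maximum principle in the half-plane $\re\tau>\eta$, this function is at least $\#J/2$ at some $\tau$ with $\re\tau=\eta$. Fix such a $\tau$, and write $\psi=\psi_\tau$, $\tilde z_j=\psi(z_j)$ and $\ell_j=\ell|\psi'(z_j)|$. Then
\begin{equation}\label{Gain}
N\ell^t\le C\log n\sum_{j\in J}\ell_j^t.
\end{equation}
By Koebe's theorems there is an absolute constant $M$ such that
\[
D(\tilde z_j,\ell_j/4)\subset\psi(K_j)\subset D(\tilde z_j,M\ell_j)\qquad(j\in J).
\]
In particular the disks $D(\tilde z_j,\ell_j/4)$ are disjoint, and $\ell_j\le48$.

Let $\theta(x)=\min\{(x-\gamma_0)^+,\gamma_1-\gamma_0\}$. Near a point outside $K$ that is not critical for $G$, let $G^*$ be a harmonic conjugate of $G$. The map $G+iG^*+(\tau-1)\theta(G)$ is locally quasiconformal with Beltrami coefficient $\mu_\tau$, so it is a holomorphic function of $\psi$. Taking real parts, we see that
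\[
\tilde G=\bigl(G+(\eta-1)\theta(G)\bigr)\circ\psi^{-1}
\]
is harmonic outside $\psi(K)$; the finitely many critical points are removable. Since $\tilde G$ is continuous, nonnegative and zero on $\psi(K)$, it is subharmonic in $\C$.

For $j\in J$ we have $\tilde G=G\circ\psi^{-1}$ near $\psi(K_j)$, where $\psi^{-1}$ is conformal. So the Riesz measure of $\tilde G$ gives mass $m_j\ge m$ to $\psi(K_j)$. By Jensen's formula, $\tilde G\ge m\log2$ at some point of the circle $|z-\tilde z_j|=2M\ell_j$.

Now let $Y=\psi(\{G\le\gamma_1\})$. This is a continuum with connected complement, and its Green function is
\[
V=(G-\gamma_1)^+\circ\psi^{-1}=\bigl(\tilde G-\gamma_0-\eta(\gamma_1-\gamma_0)\bigr)^+\ge\tilde G-m/5.
\]
We have $V(z)=\log(|z|/4)+o(1)$ at infinity, so $Y$ has capacity $4$. For each $j\in J$ we have $\tilde z_j\in Y$, and
\begin{equation}\label{Level}
V\ge m/3\ge c/n\quad\text{at some point of the circle }|z-\tilde z_j|=2M\ell_j.
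\end{equation}

\emph{Step 3: the connected case.} Let $d(z)=\dist(z,Y)$. The complement of $Y$ is the image of $\Delta$ under $4\varphi+\text{const}$, with $\varphi\in\Sigma$. All disks in this step lie in a fixed disk $\D_C$. On $\D_C\setminus Y$ we have $V\le C$, and Koebe's theorem gives
\[
V\asymp|\zeta|-1,\qquad d\asymp(|\zeta|-1)|\varphi'(\zeta)|,\qquad|\nabla V|\asymp V/d,
\]
where $\zeta$ is the corresponding point of $\Delta$. Lemma \ref{Uniform} therefore becomes
\begin{equation}\label{Whitney}
\iint_{\D_C\setminus Y}d^{\,t-2}\,V^{\Pi(t)+\epsilon}\,dA\le C.
\end{equation}

Follow the gradient line of $V$ upward from the point in \eqref{Level} until it leaves $D(\tilde z_j,3M\ell_j)$. This arc has length at least $M\ell_j$, while $\log V$ increases along it by at most $C\log n$. So it contains a point $y_j$ where $d_j=d(y_j)$ satisfies
\[
c\ell_j/\log n\le d_j\le3M\ell_j.
\]
By Harnack's inequality, $V\ge c/n$ on $D_j=D(y_j,d_j/2)$. Hence $D_j$ contributes at least $c\,d_j^tn^{-\Pi(t)-\epsilon}$ to \eqref{Whitney}.

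If $z\in D_j$, then $|z-\tilde z_j|\le C\ell_j$ and $c\,d(z)\le\ell_j\le Cd(z)\log n$. As the disks $D(\tilde z_j,\ell_j/4)$ are disjoint, each dyadic range of $\ell_j$ contains boundedly many such $j$. So no point lies in more than $C\log n$ of the $D_j$. With \eqref{Gain} we obtain
\[
N\ell^t\le C(\log n)^{t+1}\sum_{j\in J}d_j^t\le C(\log n)^{t+2}n^{\Pi(t)+\epsilon}.
\]
Since $\epsilon$ is arbitrary, the lemma follows.
\end{proof}

The next estimate takes the place of \eqref{LW}.

\begin{lem}\label{Moment}
Let $0<t<2$, $\epsilon>0$ and $n\ge2$. If $g$ is holomorphic in $\D_5$ and $|g|\le e^n$, then
\[
\iint_{\{z\in\D:\,|g(z)|\le1\}}|g'|^{2-t}\,dA\le C(t,\epsilon)\,n^{\Pi(t)+\epsilon}.
\]
\end{lem}

\begin{proof}
For $z$ in the domain of integration, let $\ell(z)$ be the largest radius, not exceeding $1/100$, such that $|g-g(z)|\le1$ on $D(z,\ell(z))$. Then $|g'(z)|\le1/\ell(z)$. The points with $\ell(z)=1/100$ contribute $O(1)$.

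For $\ell=2^{-p}$, let $X_p$ be the set of the remaining points with $\ell\le\ell(z)<2\ell$. If $z\in X_p$, then $|g|\le2$ on $D(z,\ell)$. By the Schwarz lemma, $|g-g(z)|\ge10$ somewhere in $\overline{D(z,20\ell)}$. Thus Lemma \ref{Packing} applies to $u=\log^+(|g|/2)$ and a maximal $100\ell$-separated subset $\{z_1,\dots,z_N\}$ of $X_p$. It gives
\[
\iint_{X_p}|g'|^{2-t}\,dA\le CN\ell^t\le C\min\{n^{\Pi(t)+\epsilon/2},\ n2^{-pt}\}.
\]
The sum over $p$ is at most $Cn^{\Pi(t)+\epsilon/2}\log n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}(a)]
Let $r_k=2^k$ and $U_k=\{r_{k-1}<|z|<r_k,\ |f(z)|<k\}$ for $k\ge1$. Lemma \ref{Moment}, applied to $g(z)=f(r_kz)/k$ with $n=r_k^{\rho+o(1)}$, shows that for each fixed $t\in(0,2)$,
\begin{equation}\label{Scaled}
\iint_{U_k}(r_k|f'|)^{2-t}\,dA\le r_k^{2+\rho\Pi(t)+o(1)}.
\end{equation}
Let $\lambda_k\ge0$ be the least number for which $S_k=\{z\in U_k:r_k|f'(z)|>\lambda_k\}$ has area at most $r_k^{2-\delta}$. The set $S=\bigcup S_k$ is open and does not depend on $t$. It is $\delta$-thin because $\delta<2$.

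By \eqref{Scaled} and Chebyshev's inequality, $\lambda_k^{2-t}\le r_k^{\delta+\rho\Pi(t)+o(1)}$. Hence
\[
\iint_\C\#(E_w\cap U_k)\,dA(w)\le\iint_{U_k\setminus S}|f'|^2\,dA\le\lambda_k^t\,r_k^{\rho\Pi(t)+o(1)}\le r_k^{\frac{2\rho\Pi(t)+t\delta}{2-t}+o(1)}.
\]
This holds for every $t\in(0,2)$, so the left side is at most $r_k^{\rho\Theta(\delta/\rho)+o(1)}$. By the Borel--Cantelli lemma, for almost every $w$ the number $\#(E_w\cap U_k)$ is at most $k^2$ times this bound for all large $k$.

Almost every $w$ has no preimage on the circles $|z|=r_k$, and then all but finitely many of its preimages lie in $\bigcup U_k$. Summing over $k$ completes the proof.
\end{proof}

\subsection{The examples}
For real $n\ge2$ and $\ell>0$, let $\nu(n,\ell)$ be the largest $N$ with the following property. There are $\varphi\in\Sigma$ and $N$ \emph{marked points} on the circle $|\zeta|=e^{1/n}$, with arguments at mutual distances at least $1/n$ modulo $2\pi$, at which $|\varphi'|\ge n\ell$. Clearly $\nu(n,\ell)\le2\pi n$. Moving the marked points radially and using Koebe's theorem, we get
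\begin{equation}\label{Shift}
\nu\bigl(n',c\,\ell\,(n/n')^C\bigr)\ge\nu(n,\ell)\qquad(n'\ge n),
\end{equation}
with absolute constants. The next lemma uses composition with a root transform, as in the conformal snowflakes of Pommerenke and of Beliaev and Smirnov; see \cite{BS2}.

\begin{lem}\label{Product}
There are absolute constants $c,C$ and $C_1\ge2$ such that, whenever $n_1,n_2\ge2$ and $n\ge C_1n_1n_2\log n_2$,
\[
\nu\bigl(n,c\,\ell_1\ell_2(n_1n_2/n)^C\bigr)\ge\nu(n_1,\ell_1)\,\nu(n_2,\ell_2).
\]
\end{lem}

\begin{proof}
Let $\varphi_1,\varphi_2$ be extremal for the two factors. Put $\eta=1/n_2$ and $b=\varphi_2(e^{\eta/4})$. By Koebe's theorem, $\varphi_2(\{1<|\zeta|<e^{\eta/2}\})$ contains $D(b,c\eta^2)$. Let $L=C_0\log n_2$, and define
\[
\Phi(\omega)=L+\log\bigl(\varphi_2(e^{\omega+\eta/2})-b\bigr)\qquad(\omega\in\HH).
\]
This function is univalent, and $\Phi(\omega+2\pi i)=\Phi(\omega)+2\pi i$. If the absolute constant $C_0$ is large, then $L\ge10$, $\re\Phi\ge L/2$ in $\HH$, and $\re\Phi(\omega)\le2L$ for $\re\omega\le1$. With $m=\lceil Ln_1\rceil$, the formula
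\[
\varphi(e^\omega)=\varphi_1\bigl(e^{\Phi(m\omega)/m}\bigr)
\]
defines a univalent function in $\Delta$. Its leading coefficient at infinity is $e^{(L+\eta/2)/m}\asymp1$, so an affine normalization puts it in $\Sigma$ and changes $|\varphi'|$ by a bounded factor.

Write the marked points of $\varphi_1$ as $e^{\sigma_j}$ and those of $\varphi_2$ as $e^{\omega_k+\eta/2}$. Then $\re\omega_k=\eta/2$ and $|\Phi'(\omega_k)|\ge cn_2\ell_2$. For each pair $(j,k)$, choose an integer $p$ such that $\omega_{jk}=(\omega_k+2\pi ip)/m$ satisfies
\[
\bigl|\im\bigl(\Phi(m\omega_{jk})/m-\sigma_j\bigr)\bigr|\le\pi/m<1/(2n_1).
\]
The real parts of $\Phi(m\omega_{jk})/m$ and $\sigma_j$ are both comparable to $1/n_1$. So Koebe's theorem and the chain rule give $|\varphi'(e^{\omega_{jk}})|\ge c\,n_1\ell_1n_2\ell_2$.

The points $e^{\omega_{jk}}$ lie on $|\zeta|=e^{1/n_*}$, where $n_*=2mn_2\asymp n_1n_2\log n_2$. For different $k$, their arguments differ by at least $1/(mn_2)$ modulo $2\pi$. For equal $k$ and different $j$, the integers $p$ are distinct modulo $m$, and the arguments differ by at least $2\pi/m$. This proves the lemma for $n=n_*$, and \eqref{Shift} gives it for larger $n$.
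\end{proof}

Call $(x,y)\in\R^2$ \emph{attainable} if, for every $\epsilon>0$,
\begin{equation}\label{Att}
\nu(n,n^{-y-\epsilon})\ge n^{x-\epsilon}
\end{equation}
holds for all large $n$.

\begin{lem}\label{Attain}
For every $s>0$, the pair $x=\Theta(s)$, $y=(\Theta(s)+s)/2$ is attainable.
\end{lem}

\begin{proof}
We first show that a pair is attainable if, for every $\epsilon>0$, \eqref{Att} holds for arbitrarily large $n$. Suppose it holds for $n_0$, and put $q=C_1n_0\log n_0$. By \eqref{Shift}, Lemma \ref{Product} and induction on $j$,
\[
\nu(q^j,\ell_*^j)\ge n_0^{j(x-\epsilon)},\qquad\text{where }\ell_*=c\,n_0^{-y-\epsilon}(n_0/q)^C.
\]
Values of $n$ between $q^j$ and $q^{j+1}$ are covered by \eqref{Shift}. If $n_0$ is large enough, we obtain \eqref{Att} with $2\epsilon$ in place of $\epsilon$ for all large $n$, as claimed.

The set $\cA$ of attainable pairs is closed and lies in $\{x\le1\}$. It is stable under decreasing $x$ and increasing $y$. It is also convex: for $0<\lambda<1$, apply Lemma \ref{Product} with $n_1=n^\lambda$ and $n_2=n^{1-\lambda}/(C_1\log n)$.

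Next we show that
\begin{equation}\label{Support}
\sup_{(x,y)\in\cA}(x-ty)\ge\Pi(t)\qquad(t\ge0).
\end{equation}
Fix $\epsilon>0$. Take a bounded univalent $\varphi_0$ with $\varphi_0(0)=0$ that nearly attains $B(t)$, and normalize $1/\varphi_0(1/\zeta)$ to get $\varphi\in\Sigma$. Near the unit circle $|\varphi'(\zeta)|\asymp|\varphi_0'(1/\zeta)|$. So there are arbitrarily large $n$ with
\[
\int_0^{2\pi}|\varphi'(e^{1/n+i\theta})|^t\,d\theta\ge n^{B(t)-\epsilon}.
\]
By Koebe's theorem, the sum of $(|\varphi'|/n)^t$ over $\lfloor2\pi n\rfloor$ equally spaced points of $|\zeta|=e^{1/n}$ is then at least $cn^{\Pi(t)-\epsilon}$. The numbers $|\varphi'|/n$ lie in $[cn^{-2},C]$. Sorting them dyadically, we find $\ell$ in this range with
\[
\nu(n,\ell)\,\ell^t\ge cn^{\Pi(t)-\epsilon}/\log n.
\]
Along a subsequence, $\log\nu(n,\ell)/\log n\to x$ and $\log(1/\ell)/\log n\to y$. By the first paragraph $(x,y)\in\cA$, and $x-ty\ge\Pi(t)-\epsilon$. This proves \eqref{Support}.

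Suppose now that the pair $(x_0,y_0)$ in the statement is not in $\cA$. By convexity there are $a,b\ge0$ with $\sup_\cA(ax-by)<ax_0-by_0$. Since $x\le1$ on $\cA$, we may increase $a$ slightly and so assume $a>0$. With $t=b/a$, \eqref{Support} gives
\[
2\Pi(t)<(2-t)\Theta(s)-ts.
\]
For $0<t<2$ this contradicts \eqref{Theta}. For $t=0$ it contradicts $\Theta\le1$, and for $t\ge2$ it contradicts $\Pi\ge0$.
\end{proof}

We use the following result.

\begin{thm}[Rempe-Gillen {\cite[Theorem 1.7]{Re}}]\label{Rempe}
Let $H=\{x+iy:x>-14\log^+|y|\}$. Let $T\subset\C$ be an unbounded simply connected domain, and let $\Psi:T\to H$ be a conformal isomorphism such that $\Psi(z)\to\infty$ implies $z\to\infty$. Then there is $f\in\cB$ such that, as $z\to\infty$,
\[
f(z)=e^{\Psi(z)}+O(1/z)\quad(z\in T),\qquad f(z)=O(1/z)\quad(z\notin T).
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{Main}(b)]
\emph{Construction.} Enumerate the positive rationals as $s_1,s_2,\dots$, and let $(x_j,y_j)$ be the pair that Lemma \ref{Attain} provides for $s_j$. Let $I_j$ be the set of odd multiples of $2^{j-1}$. These arithmetic progressions partition the positive integers.

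For $k\in I_j$, $k\ge k_0$, put $n=a_k$. Choose $\varphi_k\in\Sigma$ with at least $n^{x_j-o(1)}$ marked points on $|\zeta|=e^{1/n}$ at which $|\varphi_k'|\ge n^{1-y_j-o(1)}$. Here $o(1)$ refers to $k\to\infty$ in $I_j$, with $j$ fixed. After rotating $\varphi_k$ and keeping at least a quarter of the points, we may assume that they lie in $A$.

Let $\phi$ and $h_k$ be given by Lemma \ref{Glue}. Since $\rho\ge1/2$, the function $F=\phi^{1/\rho}$ is univalent in $\HH$. The function
\[
\Lambda(\xi)=\xi-14\log(\xi+28)
\]
satisfies $|\Lambda'-1|\le1/2$ on $\overline\HH$, so it is bi-Lipschitz there. For real $y$ we have $\re\Lambda(iy)<-14\log^+|y|$ and $|\im\Lambda(iy)|\le|y|$. Hence $H$ misses the boundary of $\Lambda(\HH)$. As $H$ is connected and meets $\Lambda(\HH)$, we have $H\subset\Lambda(\HH)$.

Put $T=F(\Lambda^{-1}(H))$ and $\Psi=\Lambda\circ F^{-1}$. By Lemma \ref{Glue}(i), Theorem \ref{Rempe} applies and yields $f\in\cB$. Also by (i), $\re\Psi(z)\le|z|^\rho$ in $T$, while large $x>0$ lie in $T$ and satisfy $\re\Psi(x)\ge x^\rho/3$. So $f$ has order $\rho$.

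\emph{Inverse branches.} Fix $j$ and write $(x,y)=(x_j,y_j)$. Fix $\omega_0\in\C$ and put $W=\exp D(\omega_0,1/4)$. Let $k\in I_j$ be large, and put $n=a_k$ and $R=2^{k/\rho}=n^{1/\rho+o(1)}$.

Let $\xi_m$ be the images under $h_k$ of the marked points of $\varphi_k$. By Lemma \ref{Glue}, they have mutual distances at least $c$, and
\[
\re\xi_m\asymp1,\qquad|\xi_m|\le C2^k,\qquad|\phi(\xi_m)|\asymp2^k,\qquad|\phi'(\xi_m)|\ge n^{1-y-o(1)}.
\]
Hence $|F(\xi_m)|\asymp R$ and $|F'(\xi_m)|\ge Rn^{-y-o(1)}$. Since $\phi$ is bounded on compact subsets of $\HH$, we also have $\min_m|\xi_m|\to\infty$ as $k\to\infty$.

Choose $\omega_m\in\omega_0+2\pi i\mathbb Z$ with $|\im(\omega_m-\xi_m)|\le\pi$. Each value is chosen boundedly often, so we may keep $N\ge n^{x-o(1)}$ indices for which the $\omega_m$ are distinct. For large $k$ the disks $D(\omega_m,1)$ lie in $H$. If $\omega\in D(\omega_m,1)$, then $\xi=\Lambda^{-1}(\omega)$ satisfies $\xi=\omega+14\log(\xi+28)$ and $|\xi|\asymp|\omega|$. So $\re\xi\ge1$ and $|\xi-\xi_m|\le Ck$, and the hyperbolic distance from $\xi$ to $\xi_m$ in $\HH$ is $O(\log k)$. The Schwarz--Pick lemma for $\phi$ and Koebe's theorem for $F$ now give
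\[
Rk^{-C}\le|\Psi^{-1}(\omega)|\le Rk^C,\qquad|(\Psi^{-1})'(\omega)|\ge Rn^{-y-o(1)}\qquad(\omega\in D(\omega_m,1)).
\]

By Theorem \ref{Rempe}, a branch of $\log(f\circ\Psi^{-1})$ equals $\omega+o(1)$ on $D(\omega_m,1)$, uniformly in $m$. This branch is univalent on $D(\omega_m,1/2)$, has derivative $1+o(1)$ there, and covers $D(\omega_m,1/4)$. We obtain $N$ branches $g_m:W\to\D_{Rk^C}$ of $f^{-1}$, with disjoint images, such that
\begin{equation}\label{Branches}
|g_m'|\ge Rn^{-y-o(1)}\quad\text{on }W.
\end{equation}

\emph{Counting.} Let $S$ be $\delta$-thin, and take $j$ with $s_j<\delta/\rho$. By \eqref{Branches} and the identity $2y=x+s_j$,
\[
\iint_W\#\{m:g_m(w)\in S\}\,dA(w)\le\frac{|S\cap\D_{Rk^C}|}{R^2n^{-2y-o(1)}}\le n^{x+s_j-\delta/\rho+o(1)}.
\]
So the set of $w\in W$ for which more than $N/2$ of the points $g_m(w)$ lie in $S$ has area at most $n^{s_j-\delta/\rho+o(1)}$. These bounds are summable over $k\in I_j$. By the Borel--Cantelli lemma, almost every $w\in W$ satisfies
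\[
\#(E_w\cap\D_{Rk^C})\ge N/2\ge R^{\rho\Theta(s_j)-o(1)}
\]
for all large $k\in I_j$.

Consecutive radii $Rk^C$, $k\in I_j$, have bounded ratio. The lower limit in (b) is therefore at least $\rho\Theta(s_j)$ for almost every $w\in W$. Countably many sets $W$ cover $\C\setminus\{0\}$. Letting $s_j$ increase to $\delta/\rho$ and using the continuity of $\Theta$, we obtain (b).
\end{proof}

\subsection{The size of the exponent}

\begin{proof}[Proof of Corollary \ref{Cor}]
Put $s=\delta/\rho$. From $\Pi(t)\ge(1-t)^+$ we get $\Theta(s)\ge\min\{s,1\}$. This settles the case $s\ge1$, so let $s<1$. By \eqref{BIPS}, $\Pi(t)\le(2-t)^2/4$. The choice $t=2-2\sqrt s$ in \eqref{Theta} then gives $\Theta(s)\le2\sqrt s-s$.

For the remaining bound we need
\begin{equation}\label{JM}
\Pi(2-\tau)\ge c\tau^2\qquad(0<\tau<2).
\end{equation}
The quadratic behavior of $\Pi$ at $t=2$ was found by Jones and Makarov \cite{JM}. For completeness we derive \eqref{JM} from Lemma \ref{Packing}.

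Let $\eta=\tau/10$. Start with a unit square centered at $0$, and $J$ times replace each square by its four corner squares, of relative side $(1-\eta)/2$. This gives $4^J$ squares of side $\sigma=((1-\eta)/2)^J$. Let $z_j$ be their centers, let $\ell=\sigma/100$, and let $G$ be the Green function of the complement of $\bigcup\overline{D(z_j,\ell)}$ with pole at infinity.

The corridors between the squares provide Harnack chains from $|z|=5$ to each circle $|z-z_j|=20\ell$, with $O(1/\eta)$ disks per generation. So a multiple of $G$ satisfies the hypotheses of Lemma \ref{Packing} with $n=e^{CJ/\eta}$. On the other hand,
\[
4^J\sigma^{2-\tau}=\bigl(2^\tau(1-\eta)^{2-\tau}\bigr)^J\ge e^{J\tau/4}.
\]
Letting $J\to\infty$ and then $\epsilon\to0$ in Lemma \ref{Packing} proves \eqref{JM}.

It follows that $\Theta(s)\ge\inf_{0<\tau<2}\bigl(2c\tau+(2-\tau)s/\tau\bigr)$. The expression in the infimum is at least $2\sqrt{2cs}$ for $\tau\le1$, and at least $2c\ge2c\sqrt s$ for $\tau\ge1$. This completes the proof.
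\end{proof}

\end{document}
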